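\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{TEO}{Theorem}[section]
\newtheorem{PROP}[TEO]{Proposition}
\newtheorem{LEM}[TEO]{Lemma}
\newtheorem{COR}[TEO]{Corollary}
\newtheorem{REM}[TEO]{Remark}
\numberwithin{equation}{section}

\newcommand\proj{\mathbb P}
\newcommand\C{\mathbb C}
\newcommand\OO{\mathcal O}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{A uniform gap in the Arakelov inequality for the Jacobian locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Jacobian locus, with the Siegel metric, is uniformly more hyperbolic than $A_g$ along algebraic curves. There is an absolute constant $c>0$ such that, for large $g$, every curve $Y$ in $A_g$ consisting of Jacobians of smooth curves has Hodge degree at most $(1-c)\frac g2|\chi(Y)|$. No assumption is made on the curves parametrized by $Y$, nor on how $Y$ meets the hyperelliptic locus. If $g$ is odd and one of these curves has maximal gonality, the coefficient can be lowered to $g/3+O(1)$.
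\end{abstract}

\maketitle

\section{Introduction}

The image of the period map $j:M_g\to A_g$ is expected to be strongly curved for the Siegel metric. Its second fundamental form is a lifting of the second Gaussian map (\cite{cpt}). From their study of this map, Colombo and Frediani deduced that $M_g$ is strictly more curved than $A_g$ along all Schiffer variations of a curve which is neither hyperelliptic nor trigonal (\cite{cf}, \cite{cf2}). The same approach bounds the dimension of totally geodesic submanifolds (\cite{cfg}, \cite{fp}). However, in every genus $g\geq4$ the second fundamental form vanishes in some direction (\cite{cfp}).

The holomorphic sectional curvature of $A_g$ varies between $-1$ and $-1/g$. Schiffer variations have curvature $-1$, while the global geometry of curves in $A_g$ is governed by the value $-1/g$. Let $Y$ be a smooth connected quasi-projective complex curve carrying a non-isotrivial principally polarized abelian scheme of relative dimension $g$. Let $\lambda(Y)$ be the integral over $Y$ of the first Chern form of the Hodge bundle, so that the Siegel area of $Y$ is $4\pi\lambda(Y)$. The Arakelov inequality (\cite{fa}, \cite{de}) says that
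\begin{equation}\label{arak}
\lambda(Y)\leq \frac g2\,|\chi(Y)|,
\end{equation}
where $\chi$ is the topological Euler characteristic. Equality holds only for certain Shimura curves (\cite{vz}), and these are dense in $A_g$. Lu and Zuo \cite{lz} showed that \eqref{arak} is strict for curves generically contained in the Torelli locus when $g>11$. Very recently Chen \cite{chen} has given a proof of the Coleman--Oort conjecture for $g\geq 1000$.

These results exclude equality. Here we show that curves of Jacobians cannot even come close to it. There are absolute constants $c>0$ and $g_0$ such that, if $g\geq g_0$ and all the fibres over $Y$ are Jacobians of smooth curves, then
\begin{equation}\label{gap}
\lambda(Y)\leq(1-c)\,\frac g2\,|\chi(Y)|
\end{equation}
(Theorem \ref{main}). In particular, every complete curve immersed in the Jacobian locus has average curvature at most $-(1+c)/g$. If $g\geq9$ is odd and $Y$ passes through the Jacobian of a curve of maximal gonality, we obtain the explicit coefficient $\frac{(g-1)(g-2)}{3(g-7)}$ in place of $\frac g2$ (Theorem \ref{general}).

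The main difficulty is that $Y$ need not carry a family of curves. Such a family exists only on a double cover $B$, branched at hyperelliptic points, and the number $R$ of branch points may be as large as a multiple of $|\chi(Y)|$. So an inequality for families of curves over $B$ does not give one on $Y$. As in \cite{lz}, we compare a lower bound for $R$, coming from the Miyaoka--Yau inequality, with an upper bound coming from the multiplication of canonical forms. The idea of getting the upper bound from Koszul cycles on a subsystem of dimension $2p+1$, estimated by specialization to a pair of polynomial spaces, is due to Chen \cite{chen}. He controls the branch points through the exact form of the period map along a Shimura curve, which is not available for an arbitrary curve.

Our replacement is the following observation. Each branch point determines a ribbon. If its Clifford index is small, the cotangent bundle of the total space is very unstable on that fibre, and the Miyaoka--Yau inequality improves. If its Clifford index is large, there are few Koszul cycles. With a suitable estimate for the syzygies of unbalanced K3 carpets, the two ranges overlap.

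The result has two limitations. We do not compute $c$ and $g_0$. Moreover, decomposable abelian varieties in the closure of $Y$ count as punctures in \eqref{gap}, while they do not in \cite{lz} and \cite{chen}. In particular we do not settle the Coleman--Oort conjecture for $8\leq g<1000$. It would be interesting to know whether these punctures can be removed.

In Section 2 we construct the family of curves. In Section 3 we prove the improved Miyaoka--Yau inequality. Section 4 contains the estimate for Koszul cycles on ribbons, and Section 5 the resulting bound for $R$. Double covers are treated in Section 6. We prove \eqref{gap} in Section 7 and the explicit bound in Section 8.

\section{Families of Jacobians}

By a \emph{curve of Jacobians} we mean a curve $Y$ with an abelian scheme as above, all of whose fibres are Jacobians of smooth curves of genus $g\geq3$.

A finite \'etale cover multiplies $\lambda(Y)$ and $\chi(Y)$ by its degree. So we assume that there is a level $3$ structure; the monodromy at the punctures is then unipotent. The Torelli map at level $3$ is finite over the locus of indecomposable abelian varieties. Its fibres are the sets $\{(C,\alpha),(C,-\alpha)\}$, and the two points coincide exactly when $C$ is hyperelliptic (see \cite{os}).

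Pull back the Torelli map to $Y$, and let $B^\circ$ be the normalization of a component dominating $Y$. Then $B^\circ\to Y$ is finite of degree $d\leq2$. Let $B$ be the smooth completion of $B^\circ$, and let $f:S\to B$ be the relatively minimal semistable model of the family of curves over $B^\circ$.

The ramification points of $B^\circ\to Y$ will be called \emph{branch points}, and $R$ denotes their number. If $d=2$, the general fibre of $f$ is not hyperelliptic, and $\alpha\mapsto-\alpha$ induces an involution $\sigma$ of $S$. On the fibre over a branch point, $\sigma$ is the hyperelliptic involution.

Denote by $F$ the class of a fibre, and set
$$\omega=\omega_{S/B},\qquad E=f_*\omega,\qquad \kappa=\omega^2,\qquad \lambda=\deg E=d\,\lambda(Y),\qquad \ell=\tfrac d2|\chi(Y)|.$$
Then \eqref{arak} reads $\lambda\leq g\ell$, and $|\chi(B^\circ)|=2\ell+R$. We recall that $\omega$, $E$ and $f_*\omega^{2}$ are nef, and that $\deg f_*\omega^2=\kappa+\lambda$. If $\delta$ is the number of nodes in the fibres, Noether's formula and the slope inequality (\cite{xiao}, \cite{ch}) give
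\begin{equation}\label{noether}
\left(4-\tfrac4g\right)\lambda\leq\kappa=12\lambda-\delta .
\end{equation}

\begin{LEM}\label{slopes}
The Harder--Narasimhan slopes of $E$ lie in $[0,\ell]$. Moreover $(g-2)R\leq 13\lambda$.
\end{LEM}

\begin{proof}
The bundle $E$ and its filtration are pulled back from the completion of $Y$. Let $A$ be a subbundle of the Hodge bundle there. Let $K$ be the kernel and $I\otimes\Omega^1(\log)$ the image of the Higgs field restricted to $A$. Semistability of the Higgs bundle (\cite{si}) gives $\deg K\leq0$ and $\deg A+\deg I\leq0$. Since $\deg A=\deg K+\deg I+|\chi(Y)|\rk I$, we get $2\deg A\leq|\chi(Y)|\rk A$.

If $R>0$, the map $S^2E\to f_*\omega^2$ is generically surjective and has corank $g-2$ at each branch point. Its image has nonnegative degree, so $(g-2)R\leq\kappa+\lambda\leq 13\lambda$.
\end{proof}

\section{Hyperelliptic fibres}

Let $P$ be a branch point, $C$ the fibre over $P$, and $\pi:C\to\proj^1$ the hyperelliptic map. Choose a coordinate $t$ at $P$ with $\sigma^*t=-t$. The fibre of $S/\sigma\to B/\sigma$ over the image of $P$ is a scheme $D_P$ with structure sheaf $(\OO_S/t^2)^\sigma$. It is a ribbon of arithmetic genus $g$, that is, a double structure on $\proj^1$ with conormal bundle $\OO(-g-1)$ (cf. \cite{fong}). Following \cite{be}, write
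$$\Omega^1_{D_P}|_{\proj^1}\cong\OO(-a-2)\oplus\OO(-b-2),\qquad 0\leq a\leq b,\quad a+b=g-1.$$
The integer $a=a_P$ is the \emph{Clifford index} of the ribbon.

\begin{LEM}\label{split}
We have $\Omega^1_S|_C\cong\pi^*\OO(a)\oplus\pi^*\OO(b)$.
\end{LEM}

\begin{proof}
Pull-back of forms gives a map $\pi^*(\Omega^1_{D_P}|_{\proj^1})\to\Omega^1_S|_C$, which is an isomorphism away from the Weierstrass points. At a Weierstrass point choose coordinates $(y,t)$ on which $\sigma$ acts by $-1$. The source has basis $d(y^2)$, $d(ty)$, and these are sent to $2y\,dy$, $y\,dt$. So the image is $\Omega^1_S|_C$ twisted down by the Weierstrass divisor, whose class is $\pi^*\OO(g+1)$.
\end{proof}

We use Miyaoka's inequality for subsheaves (\cite{mi1}; \cite{mi2}, Remark 4.18). Let $\Delta$ be a normal crossing divisor on a smooth projective surface, and let $\mathcal F\subset\Omega^1(\log\Delta)$ be locally free of rank two, with nef and big determinant. Then $c_1(\mathcal F)^2\leq3c_2(\mathcal F)$.

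\begin{PROP}\label{miyaoka}
For every curve of Jacobians,
$$\kappa\leq 4(g-1)\ell+\sum_P\min\{6a_P,\,2g-2\},$$
where $P$ runs over the branch points.
\end{PROP}

\begin{proof}
Let $\Delta=f^{-1}(B\setminus B^\circ)$. The bundle $\Omega^1_S(\log\Delta)$ has
$$c_1\equiv\omega+(2\ell+R)F,\qquad c_2=(2g-2)(2\ell+R).$$
Let $J$ be the set of branch points with $6a_P<2g-2$. By Lemma \ref{split}, on the fibre over $P\in J$ this bundle has a quotient line bundle $Q_P$ of degree $2a_P$. Let $\mathcal F$ be the kernel of $\Omega^1_S(\log\Delta)\to\bigoplus_{P\in J}Q_P$. It is locally free. Each modification subtracts $F$ from $c_1$ and $2g-2-2a_P$ from $c_2$. So, with $\beta=2\ell+R-|J|>0$,
$$c_1(\mathcal F)\equiv\omega+\beta F,\qquad c_2(\mathcal F)=(2g-2)\beta+2\sum_{P\in J}a_P .$$
The class $c_1(\mathcal F)$ is nef and big, with square $\kappa+2(2g-2)\beta$. Miyaoka's inequality gives $\kappa\leq(2g-2)\beta+6\sum_{P\in J}a_P$, as required.
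\end{proof}

\section{Koszul cycles on ribbons}

Let $A$ be a graded algebra and $W\to A_1$ a linear map. The space of Koszul cycles is
$$Z_q(W,A)=\ker\big(\Lambda^qW\otimes A_1\to\Lambda^{q-1}W\otimes A_2\big).$$
From now on $\dim W=2p+1$ and $N=\binom{2p}{p}$. Let $A$ be the canonical ring of a smooth curve or of a ribbon, and let $T\subset A_1$ be a subspace. We set
$$z_p(T)=\frac1N\,\min_{W\to T}\dim Z_p(W,A).$$
The minimum is attained by a general linear map, and $z_p$ is upper semicontinuous in families.

We recall some facts on K3 carpets. For $1\leq a\leq b$ let $V$ be the vector space with basis $x_0,\dots,x_a,y_0,\dots,y_b$. The carpet $X(a,b)\subset\proj^{a+b+1}$ is an arithmetically Gorenstein double structure on a rational normal scroll. Every canonical ribbon of genus $a+b+1$ and Clifford index $a$ is a hyperplane section of it (\cite{be}, Section 8). The space $I_2\subset S^2V$ of quadrics containing $X(a,b)$ has dimension $\binom{a+b-1}{2}$. By the equations in \cite{es}, it is the space of quadratic relations among the elements
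\begin{equation}\label{param}
x_i=u\,x^i(1+ie),\qquad y_j=v\,x^j
\end{equation}
of $\C[x,u,v,e]/(e^2)$.

Let $\beta_q(a,b)=\dim K_{q,1}(X(a,b))$. Raicu and Sam \cite{rs} proved that $K_{i,2}(X(a,b))=0$ for $i<a$. Hence $X(a,a)$ has the Betti numbers of a general canonical curve of genus $2a+1$. So $\beta_j(a,a)=0$ for $j\geq a$, and for $1\leq j<a$
\begin{equation}\label{balanced}
\beta_j(a,a)=\frac{(2a-j)(2a-2j)}{j+1}\binom{2a}{j-1}\leq 2(a-j)\binom{2a}{j}.
\end{equation}

\begin{LEM}\label{betti}
If $2\leq a\leq b$ and $a+b=2p-1$, then
$$\beta_p(a,b)+\beta_{p-1}(a,b)\leq N\left(\frac{b-a}{4}+\frac{\sqrt p}{2}\right).$$
\end{LEM}

\begin{proof}
We first show that, for all $b>a$ and $q\geq1$,
\begin{equation}\label{inner}
\beta_q(a,b)\leq\beta_q(a,b-1)+\beta_{q-1}(a,b-1)+\binom{a+b-2}{q}.
\end{equation}
This is a case of the inequality of Han and Kwak for inner projections \cite{hk}, and we include the argument. The space $K_{q,1}$ is the kernel of
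$$\Lambda^{q-1}V\otimes I_2\to\Lambda^{q-2}V\otimes S^3V.$$
Write $V=V'\oplus\C y$, where $y=y_b$ and $V'$ is spanned by the other variables. By \eqref{param}, no element of $I_2$ involves $y^2$, and $I_2'=I_2\cap S^2V'$ is the space of quadrics of $X(a,b-1)$. Rescaling $y$, we degenerate $I_2$ to $I_2'\oplus yU$, where $U\subset V'$ has dimension $a+b-2$. The kernel can only grow, and it becomes graded by the degree in $y$.

In degree $0$ it has dimension $\beta_q(a,b-1)$. In degree $2$ the map is injective. A cycle of degree $1$ has the form $y\wedge\xi+\xi'$, with $\xi\in K_{q-1,1}(X(a,b-1))$ and $\xi'\in\Lambda^{q-1}V'\otimes yU$. The cycles with $\xi=0$ form a copy of $\Lambda^qU$. This proves \eqref{inner}.

By iteration we obtain the coefficientwise inequality of polynomials
$$\sum_q\beta_q(a,b)\,w^q\leq(1+w)^{b-a}\sum_j\beta_j(a,a)\,w^j+(b-a)(1+w)^{a+b-2}.$$
Multiply by $1+w$ and take the coefficient of $w^p$. The last term contributes $(b-a)\binom{2p-2}{p}\leq(b-a)N/4$. By \eqref{balanced}, the first term contributes at most
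$$\sum_{j<a}2(a-j)\binom{2a}{j}\binom{2p-2a}{p-j}.$$
The numbers $\frac1N\binom{2a}{j}\binom{2p-2a}{p-j}$ form a hypergeometric distribution, symmetric about $a$ and with variance at most $p/4$. The sum is $N$ times its mean absolute deviation, so it is at most $N\sqrt p/2$.
\end{proof}

\begin{PROP}\label{cycles}
Consider a sequence of ribbons of genus $g\to\infty$ whose Clifford indices satisfy $a/g\to\tau>0$. On each of them let $T$ be a space of canonical forms of codimension $o(g)$. Then, for every sufficiently large fixed $p$,
$$\limsup\frac{z_p(T)}{g}\leq\frac{1-2\tau}{4}+\frac{1}{\sqrt p}.$$
\end{PROP}

\begin{proof}
Let $A$ be the homogeneous coordinate ring of $X(a,b)$, where $b=g-1-a$. The canonical ring of the ribbon is $A/hA$ for a linear nonzerodivisor $h$. Let $\tilde T\subset V=A_1$ be the preimage of $T$, and let $m=o(g)$ be its codimension.

Take a map $W\to\tilde T$. A cycle for $A/hA$ lifts to an element $\xi\in\Lambda^pW\otimes V$ with differential $h\xi'$, and then $\xi'\in Z_{p-1}(W,A)$. Therefore
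\begin{equation}\label{lift}
Nz_p(T)\leq\min_{W\to\tilde T}\big(\dim Z_p(W,A)+\dim Z_{p-1}(W,A)\big).
\end{equation}
The torus rescaling $x,u,v$ acts on $A$, with distinct characters on the $x_i$ and $y_j$. By semicontinuity, to bound the right hand side we may assume that $\tilde T$ is spanned by all but $m$ of these variables.

Set $a'=\lfloor\tau(2p-1)\rfloor$ and $b'=2p-1-a'$. Since $\tau\leq1/2$, we have $2\leq a'<p\leq b'$ for large $p$. Let $k$ be the largest integer such that $ka'+m\leq a$ and $kb'+m\leq b$. Then $k/g\to(1-\tau)/b'$. So $k>m$ for large $g$, and
\begin{equation}\label{kk}
0\leq g+1-k(2p-1)\leq g/p+o(g).
\end{equation}
The progressions $\{i_0+ki:0\leq i\leq a'\}$, for $0\leq i_0\leq m$, are disjoint, so one of them avoids the missing variables. The same holds for the $y_j$. Hence we can choose
$$W=\langle\, x_{i_0+ki}\ (0\leq i\leq a'),\ \ y_{j_0+kj}\ (0\leq j\leq b')\,\rangle\subset\tilde T .$$
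For $0\leq s<k$ let
$$V_s=\langle\, x_{i_0+s+ki}\ (0\leq i<a'),\ \ y_{j_0+s+kj}\ (0\leq j<b')\,\rangle .$$
The codimension of $\bigoplus V_s$ in $V$ is the number in \eqref{kk}. The subspaces $W\cdot V_s\subset A_2$ are independent, as one sees from the exponents of $x$ modulo $k$.

We now examine the Koszul differential on $\Lambda^qW\otimes V_s$. The product of two $x$ variables, or of two $y$ variables, depends only on the sum of the indices. Put $e_0=1+i_0e$ and $e_1=ke$. Up to the factor $uv\,x^{i_0+j_0+s+k(i+j)}$, the mixed products are
$$x_{i_0+ki}\cdot y_{j_0+s+kj}=e_0+ie_1,\qquad y_{j_0+kj}\cdot x_{i_0+s+ki}=e_0+\left(i+\tfrac sk\right)e_1 .$$
So the differential is the value at $\theta=s/k$ of a matrix $d(\theta)$, affine in $\theta$, which depends only on $a'$, $b'$ and $q$. Moreover $d(0)$ is a restriction of the Koszul differential of $X(a',b')$. Hence, outside a finite set of values of $\theta$ independent of $g$,
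$$\dim\ker d(\theta)\leq\beta_q(a',b')+\binom{2p+1}{q+1}.$$
All the coefficients $\binom{2p+1}{i}$ are at most $2N$. Using \eqref{kk} we get
$$\dim Z_q(W,A)\leq k\big(\beta_q(a',b')+2N\big)+2Ng/p+o(g).$$
By \eqref{lift} and Lemma \ref{betti},
$$\limsup\frac{z_p(T)}g\leq\frac{1}{2p-1}\left(\frac{b'-a'}{4}+\frac{\sqrt p}{2}+4\right)+\frac4p .$$
Since $b'-a'\leq(1-2\tau)(2p-1)+2$, the statement follows.
\end{proof}

\section{The number of branch points}

To use $z_p$ in a family we need general sections of a subbundle of $E$, with almost no loss of degree.

\begin{LEM}\label{sections}
Let $T$ be a vector bundle on $B$ with smallest Harder--Narasimhan slope $\mu$. Let $\Sigma\subset B$ be finite, and let $\varepsilon>0$. There are a finite map $\varphi:B'\to B$ of smooth connected curves, \'etale over $\Sigma$, a line bundle $L$ on $B'$ with
$$\mu-\varepsilon\leq\deg L/\deg\varphi\leq\mu,$$
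and a map $W\otimes L\to\varphi^*T$ which is general at the general point of $B'$ and at every point over $\Sigma$.
\end{LEM}

Here ``general'' means that the map satisfies prescribed nonempty open conditions, invariant under scaling.

\begin{proof}
After a cover \'etale over $\Sigma$, the slopes $\mu_i$ of $T$ are integers. Split the filtration locally near a point $Q\notin\Sigma$, and twist the $i$-th summand by $-(\mu_i-\mu)Q$. This defines a subsheaf $T'\subset T$, equal to $T$ outside $Q$, which is semistable of slope $\mu$.

Let $\mathcal P$ be the bundle of lines in $W^*\otimes T'$, let $n=\dim\mathcal P$, and let $\xi=c_1(\OO_{\mathcal P}(1))$. For rational $\nu>\mu$ the class $\xi+\nu F$ is ample, where $F$ is a fibre of $\mathcal P\to B$. Take for $B'$ a general complete intersection of $n-1$ divisors in a large multiple of this class, and let $L=\OO_{\mathcal P}(-1)|_{B'}$. The \'etaleness and the generality follow from Bertini's theorem. Finally
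$$\deg L/\deg\varphi=-\xi\cdot(\xi+\nu F)^{n-1}=n\mu-(n-1)\nu,$$
which tends to $\mu$ from below as $\nu\to\mu$.
\end{proof}

\begin{PROP}\label{branch}
Let $T\subset E$ be a subbundle of rank $r\geq2$ with smallest slope $\mu>0$. Let $p\geq2$, and let $z$ be the value of $z_p$ on the general fibre of $T$. Then
$$\left(\frac r2-z\right)R\leq\frac\kappa4+\frac{\kappa}{4(2p-1)}-\lambda-\frac{(g-1)\mu}{2}+z(2\ell-\mu).$$
\end{PROP}

\begin{proof}
Apply Lemma \ref{sections}, with $\Sigma$ consisting of the branch points and of $B\setminus B^\circ$. The new total space is smooth, and $R,\kappa,\lambda,\mu,\ell$ are all multiplied by $\deg\varphi$. We keep the same notation after this base change. It suffices to prove the inequality with $\mu$ replaced by $\mu'=\deg L>0$. We may assume that $W$ computes $z$ on the general fibre, and that $W$ and $T$ have the same base divisor on each fibre over a branch point.

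Evaluation gives an exact sequence on $S$
$$0\to M\to W\otimes\OO_S\to H\otimes I_\Gamma\to0,$$
where $H\subset\omega\otimes f^*L^{-1}$ is a line bundle and $\Gamma$ is a finite scheme. The sheaf $M$ is locally free of rank $2p$. The bundle $H$ has finite base locus, so it is nef. Since $\omega$ is nef too,
\begin{equation}\label{HH}
H^2\leq H\cdot\omega\leq\kappa-(2g-2)\mu'.
\end{equation}
Set $G=\Lambda^pM^*\cong\Lambda^pM\otimes H$ and $G'=\Lambda^pM\otimes\omega$. Both have rank $N$. We estimate $\deg f_*G'-\deg R^1f_*G'$ in two ways.

We have $c_1(G)=NH/2$ and $\ch_2(M)\geq-H^2/2$. By the splitting principle,
$$\ch_2(G)=\binom{2p-2}{p-1}\ch_2(M)+\binom{2p-2}{p-2}\frac{H^2}{2}\geq-\frac{NH^2}{4(2p-1)}.$$
Riemann--Roch and \eqref{HH} now give
\begin{equation}\label{below}
\begin{split}
\deg f_*G'-\deg R^1f_*G'&=\ch_2(G)-\tfrac12c_1(G)\cdot\omega+N\lambda\\
&\geq N\left(\lambda-\frac\kappa4+\frac{(g-1)\mu'}{2}-\frac{\kappa}{4(2p-1)}\right).
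\end{split}
\end{equation}

On the other hand, $f_*G'\subset\Lambda^pW\otimes E$ is generically the space of Koszul cycles, so it has rank $Nz$. We also have $f_*G\subset f_*G'\otimes L^{-1}$. By Lemma \ref{slopes},
$$\deg f_*G'\leq Nz\ell,\qquad\deg f_*G\leq Nz(\ell-\mu').$$
By relative duality, $f_*G$ is the dual of $R^1f_*G'$. So $R^1f_*G'$ has rank at most $Nz$, and its degree is the length of its torsion minus $\deg f_*G$.

Let $C$ be the fibre over a branch point. The kernel of $W\otimes\OO_C\to K_C$ is of the form $\pi^*M_0$, where $M_0$ is a bundle of rank $2p$ on $\proj^1$. Since $W$ and $T$ have the same base divisor, $\deg M_0\leq-(r-1)$. Now $M|_C$ is a subsheaf of $\pi^*M_0$ of the same rank. Therefore
$$h^1(G'|_C)=h^0(G|_C)\geq h^0(\proj^1,\Lambda^pM_0^*)\geq Nr/2 .$$
The formation of $R^1f_*G'$ commutes with base change, so its torsion has length at least $N(r/2-z)$ at each branch point. Thus
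$$\deg f_*G'-\deg R^1f_*G'\leq Nz(2\ell-\mu')-N\left(\frac r2-z\right)R .$$
Comparison with \eqref{below} concludes the proof.
\end{proof}

\section{Double covers}

Families of double covers of curves of small genus may have $\kappa$ close to $4\lambda$, and they need a separate argument.

\begin{PROP}\label{double}
Assume that the generic fibre of $f$ has an involution whose quotient has genus $\gamma<(g-1)/2$. Then
$$\left(7-\tfrac4g\right)\lambda\leq 6(g+\gamma)\ell .$$
\end{PROP}

\begin{proof}
The involution extends to an involution $\iota$ of $S$ over $B$. It has $m=2g+2-4\gamma>4$ fixed points on each smooth fibre. On a hyperelliptic curve only the hyperelliptic involution has more than four fixed points. So either no smooth fibre is hyperelliptic, or all are. In both cases $R=0$.

The fibres are reduced, so $\iota$ does not fix any vertical curve pointwise. Its fixed locus consists of $n\geq0$ isolated points and of a smooth horizontal curve $Z$ of degree $m$ over $B$. Let $\lambda^+$ and $\lambda^-$ be the degrees of the invariant and anti-invariant parts of $E$, and let $q$ be the genus of $B$. The holomorphic Lefschetz formula for $\OO_S$ reads
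$$\lambda^+-\lambda^--(g-2\gamma+1)(q-1)=\tfrac14(n-K_S\cdot Z).$$
We have $K_S\cdot Z=\omega\cdot Z+m(2q-2)$, and $\lambda^+\leq\gamma\ell$ by Lemma \ref{slopes}. Hence
\begin{equation}\label{lef}
\omega\cdot Z=4(\lambda^--\lambda^+)+n\geq4\lambda-8\gamma\ell .
\end{equation}

The map $Z\to B$ ramifies exactly at the nodes whose branches are exchanged by $\iota$. The ramification is simple, and $Z$ is transverse to both branches. Let $\tilde S$ be the blow-up of these nodes, $\tilde Z$ the strict transform of $Z$, and $\Delta$ the reduced preimage of $B\setminus B^\circ$. Then $\Delta+\tilde Z$ has normal crossings, and $K_{\tilde S}+\Delta$ is numerically the pull-back of $\omega+2\ell F$. By adjunction and the Hurwitz formula, $\tilde Z^2=-\omega\cdot Z$.

The pair $(\tilde S,\Delta+\frac12\tilde Z)$ is log canonical and of log general type. The orbifold Miyaoka--Yau inequality (\cite{la}) states that
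$$\left(K_{\tilde S}+\Delta+\tfrac12\tilde Z\right)^2\leq3\left(\chi(\tilde S\setminus\Delta)-\tfrac12\chi(\tilde Z\setminus\Delta)\right).$$
The left hand side is $\kappa+\frac34\,\omega\cdot Z+4\ell(2g-2+\frac m2)$, and the right hand side is $6\ell(2g-2+\frac m2)$. Therefore
$$\kappa+\tfrac34\,\omega\cdot Z\leq(4g-4+m)\ell\leq6g\ell .$$
We conclude by \eqref{noether} and \eqref{lef}.
\end{proof}

\section{The uniform bound}

\begin{TEO}\label{main}
There are absolute constants $c>0$ and $g_0$ such that every curve $Y$ of Jacobians of genus $g\geq g_0$ satisfies
$$\lambda(Y)\leq(1-c)\,\frac g2\,|\chi(Y)|.$$
\end{TEO}

\begin{proof}
Otherwise there is a sequence of curves of Jacobians with $g\to\infty$ and $\lambda\geq(1-\varepsilon^2)g\ell$, where $0<\varepsilon\to0$. Let $T$ be the part of the Harder--Narasimhan filtration of $E$ with slopes at least $(1-\varepsilon)\ell$. Let $r$ be its rank and $\mu$ its smallest slope. Lemma \ref{slopes} gives $(g-r)\varepsilon\ell\leq g\ell-\lambda$, so $g-r\leq\varepsilon g$. Thus
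$$\lambda/(g\ell)\to1,\qquad r/g\to1,\qquad\mu/\ell\to1 .$$

We claim that, for large $g$, the map defined by $T$ on the generic fibre is birational onto its image. The image has degree at least $r-1$. So if the map is not birational, it has degree two and its image has degree at most $g-1<2(r-1)$. By Clifford's theorem the series on the normalization of the image is nonspecial, and this curve has genus $\gamma\leq g-r=o(g)$. Then Proposition \ref{double} gives $7\leq6$ in the limit, which proves the claim.

By Clifford's theorem the image now has degree at least $2r-2$. By Castelnuovo's estimate (\cite{acgh}, Chapter III, \S2), the map $S^2T\to f_*\omega^2$ then has rank at least $3r-3$. Its image has slopes at least $2\mu$, and $f_*\omega^2$ is nef. Hence $\kappa+\lambda\geq2\mu(3r-3)$.

Let $a$ be the largest of the $a_P$, with $a=0$ if $R=0$. By the last inequality, \eqref{noether} and Lemma \ref{slopes}, we may pass to a subsequence along which
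$$\frac{\kappa}{g\ell}-4\to\eta\in[1,8],\qquad\frac R\ell\to\rho\in[0,13],\qquad\frac ag\to\tau\in\left[0,\tfrac12\right].$$
Proposition \ref{miyaoka} gives
\begin{equation}\label{one}
\eta\leq\min\{6\tau,2\}\,\rho .
\end{equation}
In particular $\tau>0$.

Choose a branch point $P$ with $a_P=a$. Near $P$, the pull-back of $S/\sigma\to B/\sigma$ to $B$ is a flat family of Gorenstein curves. It coincides with $f$ outside $P$, and its fibre over $P$ is the ribbon $D_P$. So $T$ specializes to a space of canonical forms on $D_P$ of codimension $g-r=o(g)$. By semicontinuity and Proposition \ref{cycles}, for every large $p$ the number $z$ in Proposition \ref{branch} satisfies
$$\limsup\frac zg\leq\frac{1-2\tau}{4}+\frac1{\sqrt p}.$$
Divide the inequality of Proposition \ref{branch} by $g\ell$. Let first $g\to\infty$ and then $p\to\infty$. We obtain
$$\frac{1+2\tau}{4}\,\rho\leq\frac{\eta+4}{4}-\frac32+\frac{1-2\tau}{4},$$
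that is,
\begin{equation}\label{two}
(1+2\tau)(\rho+1)\leq\eta .
\end{equation}

By \eqref{one} and \eqref{two} we have $1+2\tau<6\tau$, so $\tau>1/4$. Moreover $1+2\tau\geq\frac56\min\{6\tau,2\}$ for all $\tau\geq0$, so \eqref{one} gives $(1+2\tau)\rho\geq\frac56\eta$. Then \eqref{two} yields
$$\frac\eta6\geq1+2\tau>\frac32 .$$
This contradicts $\eta\leq8$.
\end{proof}

\begin{COR}
Let $g\geq g_0$, and let $Y$ be a complete curve of Jacobians whose period map is an immersion. Then the average Gaussian curvature of the Siegel metric on $Y$ is at most $-(1+c)/g$.
\end{COR}

\begin{proof}
By Gauss--Bonnet the average equals $-|\chi(Y)|/(2\lambda(Y))$.
\end{proof}

\begin{REM}
The coefficient of $|\chi(Y)|$ in Theorem \ref{main} has the right order of growth. Indeed, Teichm\"uller curves in the hyperelliptic component of the stratum $\mathcal H(g-1,g-1)$ have $\lambda(Y)=\frac{g+1}{4}|\chi(Y)|$ (\cite{ekz}).
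\end{REM}

\section{Curves of maximal gonality}

If $Y$ is not contained in the Hurwitz divisor, this divisor can replace the estimates of Sections 4 and 5.

\begin{TEO}\label{general}
Let $g=2k-1\geq9$, and let $Y$ be a curve of Jacobians which passes through the Jacobian of a curve of gonality $k+1$. Then
$$\lambda(Y)\leq\frac{(g-1)(g-2)}{3(g-7)}\,|\chi(Y)| .$$
The coefficient is smaller than $g/2$ for $g\geq17$.
\end{TEO}

\begin{proof}
Let $\mathcal D$ be the divisor of curves with a $g^1_k$. By \cite{hm}, its closure in the stack of stable curves has class
$$c_k\Big((g+3)\lambda-\frac{g+1}{6}\,\delta_0-\sum_{i\geq1}i(g-i)\delta_i\Big),\qquad c_k=\frac{3\,(2k-4)!}{k!\,(k-2)!}.$$
By \cite{hr} and \cite{vo}, on the stack of smooth curves $(k-1)\mathcal D$ is the determinant divisor of a map of vector bundles whose kernel at $C$ is $K_{k-1,1}(C,K_C)$. If $C$ is hyperelliptic, this kernel is the corresponding Koszul group of the rational normal curve of degree $2k-2$, which has dimension $(k-1)\binom{2k-2}{k}$. So $\mathcal D$ has multiplicity at least
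$$\binom{2k-2}{k}=c_k\,\frac{(g-1)(g-2)}{3}$$
at every hyperelliptic point.

The image of $B$ is not contained in the closure of $\mathcal D$. Hence
$$(g+3)\lambda\geq\frac{g+1}{6}\,\delta+\frac{(g-1)(g-2)}{3}\,R .$$
Together with \eqref{noether} and Proposition \ref{miyaoka}, this gives
$$12\lambda-4(g-1)\ell\leq\delta+(2g-2)R\leq\frac{6(g+3)}{g-2}\,\lambda .$$
So $6(g-7)\lambda\leq4(g-1)(g-2)\ell$, which is the assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{acgh} Arbarello,~E., Cornalba,~M., Griffiths,~P., Harris,~J., {\em Geometry of algebraic curves, Vol.~I}, Springer, 1985.

\bibitem{be} Bayer,~D., Eisenbud,~D., Ribbons and their canonical embeddings, {\em Trans. Amer. Math. Soc.} {\bf 347} (1995), 719--756.

\bibitem{chen} Chen,~J., On the Coleman--Oort conjecture, arXiv:2612.29287.

\bibitem{cf} Colombo,~E., Frediani,~P., Some results on the second Gaussian map for curves, {\em Michigan Math. J.} {\bf 58} (2009), 745--758.

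\bibitem{cf2} Colombo,~E., Frediani,~P., Siegel metric and curvature of the moduli space of curves, {\em Trans. Amer. Math. Soc.} {\bf 362} (2010), 1231--1246.

\bibitem{cfg} Colombo,~E., Frediani,~P., Ghigi,~A., On totally geodesic submanifolds in the Jacobian locus, arXiv:1309.1022.

\bibitem{cfp} Colombo,~E., Frediani,~P., Pirola,~G.P., Asymptotic directions in the moduli space of curves, arXiv:2405.08641.

\bibitem{cpt} Colombo,~E., Pirola,~G.P., Tortora,~A., Hodge-Gaussian maps, {\em Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)} {\bf 30} (2001), 125--146.

\bibitem{ch} Cornalba,~M., Harris,~J., Divisor classes associated to families of stable varieties, with applications to the moduli space of curves, {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 21} (1988), 455--475.

\bibitem{de} Deligne,~P., Un th\'eor\`eme de finitude pour la monodromie, in {\em Discrete groups in geometry and analysis}, Birkh\"auser, 1987, 1--19.

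\bibitem{es} Eisenbud,~D., Schreyer,~F.-O., Equations and syzygies of K3 carpets and unions of scrolls, {\em Acta Math. Vietnam.} {\bf 44} (2019), 3--29.

\bibitem{ekz} Eskin,~A., Kontsevich,~M., Zorich,~A., Sum of Lyapunov exponents of the Hodge bundle with respect to the Teichm\"uller geodesic flow, {\em Publ. Math. IH\'ES} {\bf 120} (2014), 207--333.

\bibitem{fa} Faltings,~G., Arakelov's theorem for abelian varieties, {\em Invent. Math.} {\bf 73} (1983), 337--347.

\bibitem{fong} Fong,~L.-Y., Rational ribbons and deformation of hyperelliptic curves, {\em J. Algebraic Geom.} {\bf 2} (1993), 295--307.

\bibitem{fp} Frediani,~P., Pirola,~G.P., On the geometry of the second fundamental form of the Torelli map, arXiv:1907.11407.

\bibitem{hk} Han,~K., Kwak,~S., Sharp bounds for higher linear syzygies and classifications of projective varieties, {\em Math. Ann.} {\bf 361} (2015), 535--561.

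\bibitem{hm} Harris,~J., Mumford,~D., On the Kodaira dimension of the moduli space of curves, {\em Invent. Math.} {\bf 67} (1982), 23--88.

\bibitem{hr} Hirschowitz,~A., Ramanan,~S., New evidence for Green's conjecture on syzygies of canonical curves, {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 31} (1998), 145--152.

\bibitem{la} Langer,~A., Logarithmic orbifold Euler numbers of surfaces with applications, {\em Proc. London Math. Soc.} {\bf 86} (2003), 358--396.

\bibitem{lz} Lu,~X., Zuo,~K., The Oort conjecture on Shimura curves in the Torelli locus of curves, arXiv:1405.4751.

\bibitem{mi1} Miyaoka,~Y., On the Chern numbers of surfaces of general type, {\em Invent. Math.} {\bf 42} (1977), 225--237.

\bibitem{mi2} Miyaoka,~Y., The maximal number of quotient singularities on surfaces with given numerical invariants, {\em Math. Ann.} {\bf 268} (1984), 159--171.

\bibitem{os} Oort,~F., Steenbrink,~J., The local Torelli problem for algebraic curves, in {\em Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers 1979}, Sijthoff \& Noordhoff, 1980, 157--204.

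\bibitem{rs} Raicu,~C., Sam,~S., Bi-graded Koszul modules, K3 carpets, and Green's conjecture, {\em Compos. Math.} {\bf 158} (2022), 33--56.

\bibitem{si} Simpson,~C., Harmonic bundles on noncompact curves, {\em J. Amer. Math. Soc.} {\bf 3} (1990), 713--770.

\bibitem{vz} Viehweg,~E., Zuo,~K., A characterization of certain Shimura curves in the moduli stack of abelian varieties, {\em J. Diff. Geom.} {\bf 66} (2004), 233--287.

\bibitem{vo} Voisin,~C., Green's canonical syzygy conjecture for generic curves of odd genus, {\em Compos. Math.} {\bf 141} (2005), 1163--1190.

\bibitem{xiao} Xiao,~G., Fibered algebraic surfaces with low slope, {\em Math. Ann.} {\bf 276} (1987), 449--466.

\end{thebibliography}
\end{document}
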